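\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}

\title[On the strong Birkhoff conjecture near the circle]{On the strong Birkhoff conjecture for nearly circular billiard tables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $q_0$, a billiard table which is sufficiently $C^8$-close to a disc and has integrable caustics of rotation numbers $1/q$ for all $q\geqslant q_0$ is an ellipse. No other caustics are assumed. The linearized problem has a kernel of dimension $2q_0-1$. We exclude its non-elliptic directions by an $\ell$-adic study of the nonlinear obstructions.
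\end{abstract}

\maketitle

\section{Introduction}

A billiard table in this paper is a bounded convex domain $\Omega\subset\R^2$ whose boundary is at least $C^8$ and has positive curvature. A ball travels in $\Omega$ along straight lines and bounces off $\partial\Omega$ like a ray of light. We denote by $(\theta,J)$ the oriented line with equation $z_1\cos\theta+z_2\sin\theta=J$ and direction $(-\sin\theta,\cos\theta)$. The lines meeting $\Omega$ form a cylinder, bounded above by the graph of the support function $h$ of $\Omega$. The billiard map sends each of these lines to its reflection.

A convex curve in $\Omega$ is a caustic if its tangent lines are reflected to its tangent lines. Every ellipse, the circle included, has a family of confocal caustics, and the Birkhoff conjecture says that no other table is integrable. Its strength depends on how many caustics are required. The results closest to ours are the following. 1) Bialy \cite{Bia} proved that only discs have the whole cylinder foliated by non-contractible invariant curves. Bialy and Mironov \cite{BM22} settled the case of centrally symmetric tables foliated up to rotation number $1/4$. 2) Avila, De Simoi and Kaloshin \cite{ADK} proved that a nearly circular table with integrable caustics of rotation numbers $1/q$ for \emph{all} $q\geqslant3$ is an ellipse. Kaloshin and Sorrentino \cite{KS} extended this to a neighbourhood of every ellipse. 3) Huang, Kaloshin and Sorrentino \cite{HKS} assumed integrable caustics for all $p/q<1/q_0$ and treated ellipses of small positive eccentricity, conditionally for general $q_0$. Koval \cite{Kov} treated almost every ellipse, using the rotation numbers $1/q$ and finitely many others. Huang \cite{Hua} obtained rigidity near non-circular ellipses from an interior interval of rotation numbers. 4) Two recent preprints of OpenAI \cite{O1,O2} prove that a smooth table is an ellipse if a full neighbourhood of the boundary is foliated by caustics or by invariant curves. 5) Huang and Kaloshin \cite{HK} showed that the deformations which preserve just the caustics $1/q$ with $q$ large are tangent to a finite dimensional space. They left open how small this space can be made.

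We work under the weak hypothesis of the last result.

\begin{definition}
(i) Let $0<p/q<1$ be a reduced fraction. A table is \emph{$p/q$-integrable} if its billiard map has an invariant continuous graph $J=g(\theta)$ consisting of periodic points of rotation number $p/q$.

(ii) A table is \emph{weakly $q_0$-integrable} if it is $1/q$-integrable for every $q\geqslant q_0$.
\end{definition}

\begin{remark}
An integrable rational caustic in the sense of \cite{ADK,HK} gives such a graph, with $g$ its support function. We never use convexity of the caustics.
\end{remark}

The strong Birkhoff conjecture, as formulated in \cite{KKZ}, asserts that a weakly $q_0$-integrable table is an ellipse, whatever the value of $q_0$. Our main result proves it near the circle.

\begin{theorem}\label{thm:local}
For every $q_0\geqslant3$ there is $\varepsilon>0$ such that every weakly $q_0$-integrable table with $\|h-1\|_{C^8}<\varepsilon$ is an ellipse.
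\end{theorem}

For deformations, one caustic of each large period is enough, wherever it lies.

\begin{theorem}\label{thm:def}
Let $\Omega_\tau$ be a family of tables whose support function $h_\tau(\varphi)$ is $C^\infty$ in $(\tau,\varphi)$, and let $\Omega_0$ be a disc. Let $q_0\geqslant3$. Suppose that for every $q\geqslant q_0$ there is a reduced fraction $p_q/q$ such that $\Omega_\tau$ is $p_q/q$-integrable for all $\tau$ in a neighbourhood of $0$, which may depend on $q$. Then there is a smooth family of ellipses whose support functions agree with $h_\tau$ to infinite order at $\tau=0$. If $h_\tau(\varphi)$ is real analytic, then $\Omega_\tau$ is an ellipse for all small $\tau$.
\end{theorem}

\begin{remark}
At the disc, the first order conditions remove only the Fourier modes $|k|\geqslant q_0$ of a deformation \cite{RR}. They leave a space of dimension $2q_0-1$, and Theorem \ref{thm:def} reduces it to the optimal dimension $5$. The local results in 2) and 3) rest on the injectivity of a linearized operator modulo ellipses, which fails here as soon as $q_0>3$. The theorems of \cite{O1,O2} do not apply either, since nothing is assumed between two consecutive curves of our sequence. On the other hand, our method is tied to the circle and gives no explicit $\varepsilon$. We do not prove the strong conjecture for arbitrary tables.
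\end{remark}

\begin{remark}
The proof has three steps. First, a nonlinear version of the finite dimensional reduction of \cite{HK} produces an analytic deformation. The action used there and the estimate for it come from \cite[Section 2]{O1}. We prove the estimate again because we need it for complex and for finitely smooth data. Second, the leading terms of the deformation form a formal table with only positive Fourier modes, in the spirit of the semi-standard map \cite{GP}. We show that it is a conic. The caustics of period $\ell$, a large prime, and of periods prime to $\ell$ force its coefficients to be $\ell$-adic integers. A deviation from a conic in degree $M$ then destroys the caustic of period $M\ell$. Third, we solve the linearized problem at this conic. Linear systems of the same type occur in \cite{HKS,Kov}, and cyclotomic fields were applied to them in \cite{Kov}. For earlier work on higher order obstructions at the circle, see \cite{KK,KRR}.
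\end{remark}

\section{Necessary conditions for the existence of integrable caustics}\label{sec:nec}

The billiard map has the generating function \cite{BM17}
\[
L(\theta,\theta')=2h\Big(\frac{\theta+\theta'}2\Big)\sin\frac{\theta'-\theta}2,\qquad 0<\theta'-\theta<2\pi .
\]
That is, $J=-\partial_1L$ and $J'=\partial_2L$. Since $h+h''>0$, the twist condition $\partial_1\partial_2L>0$ holds. The action of a chain $\theta_0,\dots,\theta_q$ is $\sum_jL(\theta_j,\theta_{j+1})$. A chain is \emph{stationary} if the action is critical with respect to $\theta_1,\dots,\theta_{q-1}$. Stationary chains are the same as segments of orbits.

\begin{proposition}\label{prop:const}
If a table is $p/q$-integrable, then the action is constant along every $C^1$ family of stationary chains with $\theta_q=\theta_0+2\pi p$.
\end{proposition}

\begin{proof}
On the invariant graph the map is given by an increasing homeomorphism $F$ with $F^q=\mathrm{id}+2\pi p$. Both components of the complement of the graph are invariant. By the twist condition, $\theta_{j+1}>F(\theta_j)$ along orbits in one of them and $\theta_{j+1}<F(\theta_j)$ along orbits in the other. Both contradict $\theta_q=F^q(\theta_0)$. So the orbit lies on the graph and $J_q=J_0$. The derivative of the action along the family is $(J_q-J_0)\dot\theta_0=0$.
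\end{proof}

After a translation and a homothety we may write
\begin{equation}\label{eq:norm}
h(\varphi)=H(e^{i\varphi}),\qquad H(x)=1+\sum_{|k|\geqslant2}c_kx^k .
\end{equation}
Put $x_j=e^{i\theta_j}$ and $t_j=e^{i(\theta_{j+1}-\theta_j)/2}$, so that $x_{j+1}=x_jt_j^2$, and let
\[
\begin{split}
S(x,t)&=H(xt)(t-t^{-1}),\\
J(x,t)&=\tfrac12H(xt)(t+t^{-1})-\tfrac12\,xtH'(xt)(t-t^{-1}).
\end{split}
\]
Then $S(x_j,t_j)=iL(\theta_j,\theta_{j+1})$. Regarded as a function of $x_j$ and $x_{j+1}$, it satisfies
\begin{equation}\label{eq:mom}
x_j\partial_{x_j}S=-J(x_j,t_j),\qquad x_{j+1}\partial_{x_{j+1}}S=J(x_{j+1},t_j^{-1}).
\end{equation}
Thus stationarity at the $j$-th node reads
\begin{equation}\label{eq:euler}
J(x_j,t_j)=J(x_j,t_{j-1}^{-1}).
\end{equation}

We say that a root of unity $\omega$ has \emph{period} $q$ if $\omega^2$ has order $q$. We always take $q\geqslant3$. The rotation number $p/q$ corresponds to $\omega=e^{i\pi p/q}$. Consider the chains with $x_0=x$ and $t_0\cdots t_{q-1}=\omega^q$, in the coordinates
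\begin{equation}\label{eq:v}
t_0\cdots t_{j-1}=\omega^j(1+v_j),\qquad v_0=v_q=0 .
\end{equation}
For $H=1$ the point $v=0$ is critical for $\sum_jS(x_j,t_j)$. The Hessian is $\omega-\omega^{-1}$ times the tridiagonal matrix with entries $-1,2,-1$, so its determinant is
\begin{equation}\label{eq:hess}
q\,(\omega-\omega^{-1})^{q-1}\neq0 .
\end{equation}
The critical point therefore continues uniquely, both for tables near the unit disc and as a formal power series in the $c_k$. Let $W_\omega(x;H)$ be the critical value divided by $q(\omega-\omega^{-1})$. Since $x$ and $c_k$ enter only through the products $c_kx^k$, we have
\[
W_\omega(x;H)=1+\sum_{k\in\Z}E_{\omega,k}(c)\,x^k ,
\]
where $E_{\omega,k}$ is a formal series over $\Q(\omega)$ in the monomials $c_{k_1}\cdots c_{k_n}$ with $k_1+\dots+k_n=k$. Its linear part is $q^{-1}\sum_{j=0}^{q-1}\omega^{(2j+1)k}c_k$. Hence
\begin{equation}\label{eq:lin}
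E_{\omega,k}(c)=\pm c_k+(\text{terms of degree at least two})\qquad\text{if } q\mid k,\ k\ne0 .
\end{equation}

We call a formal series $H=1+\sum_{k\geqslant2}b_kx^k\in\C[[x]]$ \emph{one-sided}. For such a series $W_\omega\in1+x\C[[x]]$, and $E_{\omega,k}$ is a polynomial in $b_2,\dots,b_k$. We say that $H$ is \emph{$\omega$-integrable} if $W_\omega(x;H)=1$. The sign of $\omega$ is irrelevant, because $S(x,-t)=-S(-x,t)$ gives $W_{-\omega}(x;H)=W_\omega(-x;H)$. By Lemma \ref{lem:conic}, the \emph{one-sided conics} $(1+\beta x^2)^{1/2}$ are $\omega$-integrable for every $\omega$ of period at least $3$.

The main theorems follow from the next three statements. In the last two, $\omega_q$ is an arbitrary root of unity of period $q$, chosen for each $q\geqslant q_0$.

\begin{theorem}\label{thm:arc}
Suppose that Theorem \ref{thm:local} fails for some $q_0$. Then there are an integer $N$ and a real analytic family of tables $\Omega_\tau$, normalized by \eqref{eq:norm}, such that $\Omega_0$ is the unit disc, $\Omega_\tau$ is not an ellipse for small $\tau>0$, and, for each $q\geqslant N$, the function $W_{e^{i\pi/q}}(\,\cdot\,;H_\tau)$ is constant for all small $\tau$.
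\end{theorem}

\begin{theorem}\label{thm:one}
A one-sided series which is $\omega_q$-integrable for all $q\geqslant q_0$ is a one-sided conic.
\end{theorem}

\begin{theorem}\label{thm:linear}
Let $H=(1+\beta x^2)^{1/2}$ with $\beta\neq0$, and let $\dot H\in x^3\C[[x]]$. If the derivative of $W_{\omega_q}$ at $H$ in the direction $\dot H$ vanishes for all $q\geqslant q_0$, then $\dot H=0$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:local} and \ref{thm:def}]
Normalize the family of Theorem \ref{thm:def} by \eqref{eq:norm}, and put $\omega_q=e^{i\pi p_q/q}$. By Proposition \ref{prop:const}, for each $q\geqslant q_0$ the function $W_{\omega_q}(\,\cdot\,;H_\tau)$ is constant for small $\tau$. We use only this consequence of the hypothesis. The argument therefore also excludes the family of Theorem \ref{thm:arc}, and proves Theorem \ref{thm:local}.

Replace each $c_k(\tau)$ by its Taylor series, and let $\ord$ denote the order of vanishing at $\tau=0$. The tables are real, so $\ord c_{-k}=\ord c_k\geqslant1$. We have
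\begin{equation}\label{eq:formal}
E_{\omega_q,k}(c(\tau))=0,\qquad q\geqslant q_0,\quad k\neq0 .
\end{equation}
At each order in $\tau$ these sums converge absolutely. Indeed, only monomials of bounded degree contribute, their coefficients grow polynomially in the indices, and the Taylor coefficients of $h_\tau$ are smooth.

We claim that for every $\lambda>0$,
\begin{equation}\label{eq:weights}
\ord c_k\geqslant\lambda|k|\ \text{ for }|k|<q_0\quad\Longrightarrow\quad \ord c_k\geqslant\lambda|k|\ \text{ for all }k .
\end{equation}
We show by induction on $n\geqslant1$ that $\ord c_k\geqslant\min(\lambda|k|,n)$ for all $k$. For $|k|\geqslant q_0$, equations \eqref{eq:lin} and \eqref{eq:formal} with $q=|k|$ express $c_k$ through monomials of degree at least two. If a factor of such a monomial has order at least $n$, then the monomial has order at least $n+1$. Otherwise it has order at least $\lambda\sum|k_j|\geqslant\lambda|k|$. This proves \eqref{eq:weights}.

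If $c_k=0$ for all $|k|<q_0$, then $c=0$ by \eqref{eq:weights}, and we are done. Otherwise put
\[
\lambda=\min_{2\leqslant k<q_0}\frac{\ord c_k}{k}\in\Q .
\]
For $k\geqslant2$ let $b_k$ be the coefficient of $\tau^{\lambda k}$ in $c_k$, which is zero if $\lambda k\notin\Z$. For $k>0$, a monomial of $E_{\omega,k}$ containing a negative index has order greater than $\lambda k$. Taking the coefficient of $\tau^{\lambda k}$ in \eqref{eq:formal}, we see that $H=1+\sum b_kx^k\neq1$ is $\omega_q$-integrable for all $q\geqslant q_0$. By Theorem \ref{thm:one}, $H=(1+2b_2x^2)^{1/2}$ and $b_2\neq0$.

The ellipses normalized by \eqref{eq:norm} have support functions proportional to $(1+\beta e^{2i\varphi}+\bar\beta e^{-2i\varphi})^{1/2}$. Near the disc they are analytically parametrized by $c_2$. Let $c^*(\tau)$ be the family of ellipses with $c^*_2(\tau)=c_2(\tau)$. Ellipses are $p/q$-integrable whenever $q\geqslant3$, so the preceding argument applies to $c^*$ with $q_0=3$. Thus $\ord c^*_k\geqslant\lambda|k|$, and the leading coefficients of $c^*$ form the same series $H$.

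Suppose that the formal series $d=c-c^*$ is not zero. The numbers $\ord d_k-\lambda|k|$ are nonnegative, even in $k$, and lie in a discrete set. So their minimum $s$ is attained at a positive $k$. Let $\dot b_k$ be the coefficient of $\tau^{s+\lambda k}$ in $d_k$. Then $\dot H=\sum_{k\geqslant3}\dot b_kx^k\neq0$. Expand $E_{\omega_q,k}(c)-E_{\omega_q,k}(c^*)=0$ into monomials having one factor from $d$ and all other factors from $c$ or $c^*$. For $k>0$ the coefficient of $\tau^{s+\lambda k}$ is the derivative of the polynomial $E_{\omega_q,k}$ at $b$ in the direction $\dot b$. Its vanishing contradicts Theorem \ref{thm:linear}.

Hence $c$ and $c^*$ have the same Taylor series. If the family is analytic, it coincides with the family of ellipses for small $\tau$.
\end{proof}

Theorems \ref{thm:arc}, \ref{thm:one} and \ref{thm:linear} are proved in Sections \ref{sec:arc}, \ref{sec:one} and \ref{sec:linear}, which are independent of each other.

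\section{Estimates for the action and proof of Theorem \ref{thm:arc}}\label{sec:arc}

Here we need estimates which are uniform in $q$. In this section $x$ denotes the Lazutkin parameter \cite{Laz}. Let $r=h+h''$, rescale the table so that $\int_0^{2\pi}r^{1/3}d\varphi=2\pi$, and put $x=\int_0^\varphi r^{1/3}$. Define a $2\pi$-periodic function $u$ by
\[
\varphi'(x)=e^{u(x)},\qquad\text{so that}\qquad r(\varphi(x))=e^{-3u(x)} .
\]
If $h\to1$ in $C^8$, then $u\to0$ in $C^6$. A real periodic function $u$, with $\varphi=\int_0^xe^u$, comes from a table if and only if
\begin{equation}\label{eq:closed}
\int_0^{2\pi}e^u\,dx=2\pi,\qquad\int_0^{2\pi}e^{-2u}\cos\varphi\,dx=\int_0^{2\pi}e^{-2u}\sin\varphi\,dx=0 .
\end{equation}
The affine curvature of the boundary is $r^{-4/3}-\frac12\frac{d^2}{ds^2}r^{2/3}$, where $ds=e^{-2u}dx$ is the arc length. So the table is an ellipse if and only if
\begin{equation}\label{eq:ell}
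e^{2u}(u''+e^{2u})\quad\text{is constant.}
\end{equation}

Let $D(X,Y)=\int_{\varphi(X)}^{\varphi(Y)}h-L(\varphi(X),\varphi(Y))$. The integral telescopes along chains, so $D$ and $L$ have the same stationary chains. Integration by parts gives
\begin{equation}\label{eq:D}
\begin{split}
D(X,Y)={}&\int_X^\mu\big(1-\cos(\varphi(z)-\varphi(X))\big)e^{-2u(z)}dz\\
&+\int_\mu^Y\big(1-\cos(\varphi(Y)-\varphi(z))\big)e^{-2u(z)}dz,
\end{split}
\end{equation}
where $2\varphi(\mu)=\varphi(X)+\varphi(Y)$. We use \eqref{eq:D} to define $D$ near the diagonal also when \eqref{eq:closed} fails.

Call a periodic function $u$ \emph{$0$-admissible} if it is real, $C^6$, and $|u^{(j)}|\leqslant1$ for $0\leqslant j\leqslant6$. For $1\leqslant\sigma\leqslant2$, call it \emph{$\sigma$-admissible} if it is holomorphic in the strip $|\im x|<\sigma$ and satisfies the same bounds there. In that case it need not be real. We write $\hat v_k$ for Fourier coefficients, and
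\[
\|v\|_\sigma^2=\sum_k|\hat v_k|^2e^{2\sigma|k|}.
\]
All constants in this section are absolute. When $\sigma=0$, all variables are real and conditions on imaginary parts are omitted.

\begin{lemma}\label{lem:chain}
Let $q$ be large, $a=2\pi/q$, and let $u$ be $\sigma$-admissible. For $|\im x|\leqslant\sigma-1/q$ there is a chain $X_0=x,X_1,\dots,X_q=x+2\pi$, stationary for $D$, with
\[
X_j=x+ja+O(q^{-2}),\qquad\partial_xX_j=1+O(q^{-2}).
\]
It does not depend on $\sigma$, and $X_j-x$ is periodic. It is $C^1$ along segments of admissible functions, and holomorphic in $(x,u)$ if $\sigma>0$.
\end{lemma}

\begin{proof}
Put $T=Y-X$, and work in the convex set where $|T|\leqslant2a$ and $|\im X|,|\im Y|\leqslant\sigma-\frac1{4q}$. There $\mu=\frac{X+Y}2+O(|T|^2)$ is well defined, and $\mu$ and $D$ have bounded derivatives up to order $7$. From \eqref{eq:D} we get $D=T^3/24+O(T^4)$ and $D(Y,X)=-D(X,Y)$. The second identity forces the coefficient of $T^4$ to vanish. By Taylor's formula,
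\[
D(X,Y)=T^3/24+T^5R(X,Y),\qquad\|R\|_{C^2}=O(1).
\]
Define $y$ and $y'$ by $y^2=-8\partial_1D$ and $y'^2=8\partial_2D$, with $y/T$ and $y'/T$ close to $1$. Then
\[
y^2=T^2+8T^4(5R-T\partial_1R),\qquad y'^2-y^2=8T^5(\partial_1R+\partial_2R).
\]
So for $|y-a|\leqslant q^{-2}$ and $|\im X|\leqslant\sigma-\frac1{2q}$ we obtain a map
\[
Y=X+y+y^3f_1(X,y),\qquad y'=y+y^4f_2(X,y),
\]
with $f_1,f_2$ bounded in $C^1$. Its orbits are stationary chains.

Start from $X_0=x$ and $|qy_0-2\pi|\leqslant\frac1{10q}$. By induction, for $j\leqslant q$ we have $y_j=y_0+O(q^{-3})$ and $X_j=x+jy_0+O(q^{-2})$, and the orbit stays in the domain of the map. In the variables $(X,qy)$ the Jacobian matrix of one step is $\left(\begin{smallmatrix}1&1/q\\0&1\end{smallmatrix}\right)+O(q^{-3})$. Hence that of $j\leqslant q$ steps is $\left(\begin{smallmatrix}1&j/q\\0&1\end{smallmatrix}\right)+O(q^{-2})$. By the contraction principle, the equation $X_q=x+2\pi$ has a unique solution $y_0$ in the given range, and $qy_0=2\pi+O(q^{-2})$ in the $C^1$ norm in $x$. This gives the estimates. The other assertions follow from uniqueness and the implicit function theorem.
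\end{proof}

Let $A_q(x;u)=\sum_jD(X_j,X_{j+1})$. For $n=\pm q$ define
\[
F_n(u)=\frac{q^2}{6\pi}\cdot\frac1{2\pi}\int_0^{2\pi}A_q(x;u)e^{-inx}dx .
\]
By Proposition \ref{prop:const}, $A_q$ is constant and $F_n(u)=0$ if $u$ comes from a $1/q$-integrable table. In particular $F_n(0)=0$.

\begin{lemma}\label{lem:row}
If $u$ and $u+v$ are $\sigma$-admissible and $q=|n|$ is large, then
\[
|F_n(u+v)-F_n(u)-\hat v_n|\leqslant Cq^{-1}e^{-\sigma q}\|v\|_\sigma .
\]
\end{lemma}

\begin{proof}
The admissible functions form a convex set, so it suffices to estimate the derivative of $F_n$ in the direction $v$. By stationarity we may keep the nodes fixed. We may also keep $\mu$ fixed, because the two integrands in \eqref{eq:D} agree at $\mu$. The derivative of $D(X,Y)$ is then $\int K(z)v(z)dz$ along the broken line from $X$ through $\mu$ to $Y$. On its first segment,
\[
\begin{split}
K(z)={}&e^{u(z)}\int_z^\mu\sin(\varphi(w)-\varphi(X))e^{-2u(w)}dw
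-2\big(1-\cos(\varphi(z)-\varphi(X))\big)e^{-2u(z)}\\
={}&\tfrac12(\mu-X)^2-\tfrac32(z-X)^2+O(q^{-3}).
\end{split}
\]
On the second segment the same holds with $Y$ in place of $X$.

Parametrize the $j$-th broken line piecewise linearly by $s\in[0,1]$, with $s=1/2$ at $\mu$. By Lemma \ref{lem:chain}, the resulting point $z_j(x,s)$ satisfies
\[
z_j=x+(j+s)a+O(q^{-2}),\qquad\partial_sz_j=a+O(q^{-2}),\qquad\partial_xz_j=1+O(q^{-1}).
\]
With $k(s)=\frac18-\frac32\min(s,1-s)^2$, the derivative of $A_q$ is therefore
\[
\sum_{j=0}^{q-1}\int_0^1\big(a^3k(s)+O(q^{-4})\big)\,v(z_j(x,s))\,ds .
\]
If $\sigma>0$, move the integral over $x$ to the line $\im x=\mp(\sigma-1/q)$, on which $|e^{-inx}|=e^{1-\sigma q}$. In all cases
\[
\int|v(z_j(x,s))|\,|dx|\leqslant C\|v\|_\sigma .
\]
For $\sigma=0$ this is a change of variables. For $\sigma>0$ it holds because $|v(z_j)|$ is at most four times the mean of $|v|$ over the disc of radius $\frac1{2q}$ about $x+(j+s)a$.

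Now $e^{-inx}=e^{\pm2\pi is}e^{-inz_j}\,\partial_xz_j\,(1+O(q^{-1}))$. By a change of variables, or by Cauchy's theorem,
\[
\frac1{2\pi}\int v(z_j)e^{-inx}dx=e^{\pm2\pi is}\,\hat v_n+O\big(q^{-1}e^{-\sigma q}\|v\|_\sigma\big).
\]
The lemma follows, since $\int_0^1k(s)e^{\pm2\pi is}ds=\frac3{4\pi^2}$ and $qa^3\cdot\frac3{4\pi^2}=\frac{6\pi}{q^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arc}]
Let $\mathcal B$ be the complex Banach space of periodic functions with the norm
\[
\|u\|_{\mathcal B}=\sup_k\,(1+|k|)^8e^{|k|}|\hat u_k| .
\]
There is $\delta>0$ such that every $u$ with $\|u\|_{\mathcal B}<\delta$ is $1$-admissible and, for each $m\geqslant1$, its truncation $u_m$ to the modes $|k|\leqslant m$ is $(1+1/m)$-admissible. Take $m=q^{29/30}$. Apply Lemma \ref{lem:row} to the pair $0,u_m$ with $\sigma=1+1/m$, and to the pair $u_m,u$ with $\sigma=1$. Since $\|u-u_m\|_1\leqslant Cm^{-15/2}$, we obtain for $n=\pm q$
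\[
|F_n(u)-\hat u_n|\leqslant Cq^{-1}e^{-q}\big(e^{-q/m}+m^{-15/2}\big)\leqslant C'q^{-8-1/4}e^{-q}.
\]
Hence the series
\[
\mathcal N(u)=\sum_{|n|\geqslant N}\big(\hat u_n-F_n(u)\big)e^{inx}
\]
converges uniformly on the ball of radius $\delta$ to a holomorphic map into $\mathcal B$, bounded by $CN^{-1/4}$. Fix $N\geqslant q_0$ large. By the Cauchy estimates, $\mathcal N$ is a contraction of the closed ball of radius $\delta/2$ into the ball of radius $\delta/4$.

For each trigonometric polynomial $\xi$ of degree less than $N$ with $\|\xi\|_{\mathcal B}<\delta/4$, let $U(\xi)$ be the solution of $U=\xi+\mathcal N(U)$. It is holomorphic in $\xi$, real for real $\xi$, and $U(0)=0$. Its modes $|n|<N$ are those of $\xi$, and $F_n(U(\xi))=0$ for $|n|\geqslant N$.

Let $u$ come from a weakly $q_0$-integrable table close to the unit disc, and let $\xi$ consist of its modes $|n|<N$. Then $v=u-U(\xi)$ has only modes $|n|\geqslant N$. Lemma \ref{lem:row} with $\sigma=0$ gives $|\hat v_n|\leqslant C\|v\|_0/|n|$. We may assume that $2C^2\sum_{q\geqslant N}q^{-2}<1$, and then $v=0$. Thus $u=U(\xi)$.

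Let $\mathcal Z$ be the set of real $\xi$ for which $U(\xi)$ satisfies \eqref{eq:closed} and all $A_q(\,\cdot\,;U(\xi))$, $q\geqslant N$, are constant. Let $\mathcal Z_0\subset\mathcal Z$ be defined by the additional condition \eqref{eq:ell}. Each of these is the set of real common zeros of a family of functions holomorphic in a fixed ball. An arbitrary intersection of complex analytic sets is analytic \cite{Chi}, so $\mathcal Z$ and $\mathcal Z_0$ are real analytic sets.

If Theorem \ref{thm:local} fails, then $0$ lies in the closure of the semianalytic set $\mathcal Z\setminus\mathcal Z_0$. The curve selection lemma \cite{Loj} gives a real analytic curve $\xi(\tau)$ with $\xi(0)=0$ and $\xi(\tau)\in\mathcal Z\setminus\mathcal Z_0$ for small $\tau>0$. By analyticity it lies in $\mathcal Z$ for all small $\tau$. The functions $U(\xi(\tau))$ define an analytic family of tables, which we normalize by \eqref{eq:norm}. For fixed $q\geqslant N$, the chains of Lemma \ref{lem:chain} tend to the equally spaced ones as $\tau\to0$. So for small $\tau$ they are the chains which define $W_{e^{i\pi/q}}$, and this function is constant together with $A_q$.
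\end{proof}

\section{Proof of Theorem \ref{thm:one}}\label{sec:one}

In this section $H$ is one-sided. We first recover the invariant curve from the action.

\begin{lemma}\label{lem:curve}
Let $H$ be $\omega$-integrable, with $\omega$ of period $q$. There is a series $t(x)=\omega+O(x)$ such that $\gamma(x)=x\,t(x)^2$ satisfies $\gamma^q=\mathrm{id}$, and the chain defining $W_\omega$ is $x_j=\gamma^j(x)$, $t_j=t(x_j)$. Equation \eqref{eq:euler} holds for all $j\in\Z$.
\end{lemma}

Here and below $\gamma^j$ denotes the $j$-th iterate.

\begin{proof}
By \eqref{eq:mom}, applying $x\partial_x$ to the critical value gives $J(x,t_{q-1}^{-1})-J(x,t_0)$. This vanishes, so the closed chain is stationary at every node. Its cyclic shift is then a stationary chain starting at $x_1$. By uniqueness, $t_{j+1}(x)=t_j(x_1(x))$. Take $t=t_0$.
\end{proof}

Let $\ell$ be an odd prime, $\C_\ell$ the completed algebraic closure of $\Q_\ell$, $\OO$ its ring of integers, and $\mm\subset\OO$ the maximal ideal. Fix $\varpi$ with $\varpi^{\ell-1}=-\ell$. For a root of unity $\zeta\neq1$ we have $|\zeta-1|=|\varpi|$ if its order is $\ell$, and $|\zeta-1|=1$ if its order is prime to $\ell$. A series is \emph{integral} if its coefficients lie in $\OO$. Congruences between series are meant coefficientwise. The definition of $\omega$-integrability and Lemma \ref{lem:curve} are algebraic, and we now use them over $\C_\ell$.

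The first part of the next lemma is a form of the standard trace estimate of ramification theory \cite[Chapter V]{Ser}.

\begin{lemma}\label{lem:trace}
Let $\gamma(x)=x(1+\varpi g(x))$ with $g=\sum g_kx^k\in\C_\ell[[x]]$, and put $\Tr F=\sum_{j=0}^{\ell-1}F\circ\gamma^j$.
\begin{enumerate}
\item If $g$ and $F$ are integral, then $F\circ\gamma\equiv F\pmod\varpi$ and $\Tr F\equiv0\pmod\ell$.
\item Suppose that $\gamma^\ell=\mathrm{id}$, that $k$ is a positive multiple of $\ell$, and that $g_0,\dots,g_{k-1}\in\OO$. Then $g_k\in\OO$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\Delta F=F\circ\gamma-F$ maps $\OO[[x]]$ into $\varpi\OO[[x]]$. Moreover $\Tr=\sum_{j=1}^\ell\binom\ell j\Delta^{j-1}$. The last term is divisible by $\varpi^{\ell-1}$, and the other binomial coefficients are divisible by $\ell$. This proves (1).

For (2), define $\tilde\gamma$ using only $g_0,\dots,g_{k-1}$. By (1) applied to $\tilde\gamma$, the series $\tilde\gamma^\ell(x)-x=\Tr\Delta x$ is divisible by $\ell\varpi$. With $\zeta=\gamma'(0)$, the coefficient of $x^{k+1}$ in $\gamma^\ell-\tilde\gamma^\ell$ is
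\[
\varpi g_k\sum_{j=0}^{\ell-1}\zeta^{\ell-1-j}\zeta^{j(k+1)}=\ell\varpi\zeta^{-1}g_k .
\]
Hence $g_k\in\OO$.
\end{proof}

\begin{lemma}\label{lem:block}
Let $H$ be integral, and let $\omega$ have period $q$ prime to $\ell$. In \eqref{eq:v} replace $v_q=0$ by $1+v_q=(1+y)^{1/2}$, so that $x_q=x(1+y)$. Then the critical point $v(x,y)$ and the critical value $S_\omega(x,y)$ of $\sum_{j<q}S(x_j,t_j)$ are integral series in $x,y$. In particular, $W_\omega(x;H)$ is integral.

If series $y(x),v_1(x),\dots,v_{q-1}(x)\in\C_\ell[[x]]$ with constant terms in $\mm$ form a stationary chain, then $v(x)=v(x,y(x))$.
\end{lemma}

\begin{proof}
The action lies in $\OO[[x,y,v]]$ and its Hessian determinant \eqref{eq:hess} is a unit. The formal implicit function theorem over $\OO$ gives the first assertion, and $S_\omega(x,0)=q(\omega-\omega^{-1})W_\omega(x;H)$. The gradient of the action in $v$ equals an invertible matrix over $\OO[[x,y,v]]$ times $v-v(x,y)$. Substituting for $y$ and $v$ series with constant terms in $\mm$ is a ring homomorphism to $\C_\ell[[x]]$. This gives the last assertion.
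\end{proof}

\begin{lemma}\label{lem:integral}
Let $H$ be $\omega_q$-integrable for all $q\geqslant q_0$, and let $\ell\geqslant q_0$. If $b_k\in\OO$ for $k<q_0$, then $H$ is integral.
\end{lemma}

\begin{proof}
Choose the sign of $\omega=\pm\omega_\ell$ so that $\omega^\ell=1$, and take $t$ and $\gamma$ from Lemma \ref{lem:curve}. Write $t=1+\varpi\eta$ with $\eta=\sum\eta_kx^k$. Then $\eta_0$ is a unit, and $\gamma(x)=x(1+\varpi g)$ with $g=2\eta+\varpi\eta^2$. We prove by induction on $k\geqslant1$ that $b_k$ and $\eta_k$ are integral, where $b_1=0$.

Suppose first that $\ell\nmid k$. If $k\geqslant q_0$, apply Lemma \ref{lem:block} to $\omega_k$ and to the truncation of $H$ to degrees less than $k$. By \eqref{eq:lin} and $E_{\omega_k,k}(b)=0$ we get $b_k\in\OO$. For $\eta_k$ we use \eqref{eq:euler} in the form
\begin{equation}\label{eq:euler2}
J\big(\gamma(x),t(\gamma(x))\big)-J\big(\gamma(x),t(x)^{-1}\big)=0 .
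\end{equation}
For any integral $H$ and $\eta$, the left hand side is divisible by $\varpi^3$. Indeed, $J(x,1)=H(x)$ and $\partial_tJ(x,1)=0$, so $J=H(x)+(t-1)^2J_2$ with $J_2\in\OO[[x,t-1]]$, while
\[
t\circ\gamma-1\equiv\varpi\eta,\qquad t^{-1}-1\equiv-\varpi\eta\pmod{\varpi^2}.
\]
Apply this to $H$ truncated to degrees at most $k$ and $\eta$ truncated to degrees less than $k$. Since $J(0,t)=(t+t^{-1})/2$, restoring $\eta_k$ changes the coefficient of $x^k$ in \eqref{eq:euler2} by
\[
\tfrac12(1-\omega^{-2})(\omega^{2k}-1)\,\varpi\eta_k .
\]
The factor multiplying $\eta_k$ has absolute value $|\varpi|^3$. So $\eta_k\in\OO$.

Now suppose that $\ell\mid k$. Lemma \ref{lem:trace}(2) gives $g_k\in\OO$. Since $g_k-2\omega\eta_k\in\OO$, also $\eta_k\in\OO$. The action $\Tr S(x,t(x))$ is constant, so its coefficient of $x^k$ vanishes. The term $b_kx^k$ of $H$ contributes $\ell(\omega-\omega^{-1})b_k$ to this coefficient. The rest is computed from integral truncations of $H$ and $\eta$. It is divisible by $\ell\varpi$, by Lemma \ref{lem:trace}(1) and because $t-t^{-1}$ is divisible by $\varpi$. Hence $b_k\in\OO$.
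\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Let $H^*=(1+2b_2x^2)^{1/2}=1+\sum b^*_kx^k$. Suppose that $H\neq H^*$, and let $M\geqslant3$ be the first index with $b_M\neq b_M^*$.

By \eqref{eq:lin}, all $b_k$ are polynomials over $\overline\Q$ in $b_2,\dots,b_{q_0-1}$. Our assumptions are polynomial equations over $\overline\Q$ in these finitely many unknowns, together with the inequation $b_M\ne b_M^*$. By the Nullstellensatz we may assume that all $b_k$ are algebraic. Take a prime $\ell>\max(q_0,M)$ and an embedding $\overline\Q\subset\C_\ell$ such that $b_2,\dots,b_{q_0-1}$ are integral and $b_M-b_M^*$ is a unit. Every large prime will do. By Lemma \ref{lem:integral}, $H$ is integral. We show that it cannot be $\omega_{M\ell}$-integrable.

\smallskip
\emph{Step 1: blocks of $M$ reflections.} Write $\omega_{M\ell}=\omega\xi$, where $\omega$ has period $M$ and $\xi$ has order $\ell$. Let $\gamma$ be given by Lemma \ref{lem:curve} for $\omega_{M\ell}$, and put
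\[
\Gamma(x)=\gamma^M(x)=x(1+y(x)).
\]
Then $\Gamma^\ell=\mathrm{id}$, and $\zeta=\Gamma'(0)=\xi^{2M}$ has order $\ell$. From now on $\Tr$ refers to $\Gamma$.

In the coordinates \eqref{eq:v} attached to $\omega$, the first $M$ links of the chain have $v_j(0)=\xi^j-1\in\mm$. By Lemma \ref{lem:block} their action is $\Sigma(x,y(x))$, where $\Sigma=S_\omega$. By \eqref{eq:mom}, the value of $J$ at the end of the block is $(1+y)\partial_y\Sigma$, and its increment over the block is $x\partial_x\Sigma$. Put
\[
P(x)=\big((1+y)\partial_y\Sigma\big)(x,y(x)),\qquad Q(x)=\big(x\partial_x\Sigma\big)(x,y(x)).
\]
Stationarity between consecutive blocks and the constancy of the total action give
\begin{equation}\label{eq:two}
P\circ\Gamma-P=Q\circ\Gamma,\qquad\Tr\Sigma(x,y(x))=\mathrm{const}.
\end{equation}

\smallskip
\emph{Step 2: the shape of $\Sigma$.} For $x=0$ all $t_j$ in a block are equal. Hence
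\[
\Sigma(0,y)=M\big(\omega(1+y)^{1/(2M)}-\omega^{-1}(1+y)^{-1/(2M)}\big),
\]
and $(1+y)\partial_y\Sigma(0,y)=s_1+s_2y+O(y^2)$ with
\[
s_1=\frac{\omega+\omega^{-1}}2,\qquad s_2=\frac{\omega-\omega^{-1}}{4M}.
\]
Both are units, because $\omega^2$ has order $M\geqslant3$ prime to $\ell$. (For $M=2$ we would have $s_1=0$, which is why the argument does not exclude conics.) Since $H^*$ is $\omega$-integrable, \eqref{eq:lin} gives
\[
\Sigma(x,0)=\Sigma(0,0)+Bx^M+O(x^{M+1}),\qquad B=\pm M(\omega-\omega^{-1})(b_M-b_M^*),
\]
and $B$ is a unit.

Equations \eqref{eq:two} remain true if we subtract from $\Sigma$ a constant or an expression $\Psi(x(1+y))-\Psi(x)$. Take $\Psi=\sum_{j=1}^{M-1}\psi_jx^j/j$, where $\psi_j$ is the coefficient of $x^jy$ in $\Sigma$. This polynomial is integral because $M<\ell$. So we may assume that $\Sigma(0,0)=0$ and
\begin{equation}\label{eq:shape}
\Sigma(x,y)-\Sigma(0,y)-Bx^M\in(x^{M+1},\,x^My,\,xy^2)\subset\OO[[x,y]].
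\end{equation}

\smallskip
\emph{Step 3: rescaling.} Choose $\lambda$ with $\lambda^M=\varpi^2$, so that $|\varpi|<|\lambda|<1$. Substitute $x=\lambda z$ and $y=\varpi g$. By \eqref{eq:shape},
\begin{equation}\label{eq:scaled}
\Sigma\equiv s_1\varpi g\pmod{\varpi^2},\qquad(1+y)\partial_y\Sigma=s_1+\varpi G,\qquad x\partial_x\Sigma=\varpi^2V .
\end{equation}
Here $G(z,g)$ and $V(z,g)$ are integral series, their coefficients of each power of $z$ converge for $|g|\leqslant1$, and
\begin{equation}\label{eq:GV}
G\equiv s_2g\pmod\lambda,\qquad V\equiv MBz^M\pmod\lambda,\qquad V(0,g)=0 .
\end{equation}
In the coordinate $z$ we have $\Gamma(z)=z(1+\varpi g(z))$, where $g(z)=y(\lambda z)/\varpi=\sum g_kz^k$. Put $\widetilde G(z)=G(z,g(z))$ and $\widetilde V(z)=V(z,g(z))$. The first equation in \eqref{eq:two} becomes
\begin{equation}\label{eq:pend}
\widetilde G\circ\Gamma-\widetilde G=\varpi\,\widetilde V\circ\Gamma .
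\end{equation}

We claim that $g(z)$ is integral. The coefficient $g_0=(\zeta-1)/\varpi$ is a unit. Suppose that $g_0,\dots,g_{k-1}\in\OO$. If $\ell\mid k$, then $g_k\in\OO$ by Lemma \ref{lem:trace}(2). If $\ell\nmid k$, truncate $g$ to degrees less than $k$. Both sides of \eqref{eq:pend} then become divisible by $\varpi$, by Lemma \ref{lem:trace}(1). Restoring $g_k$ changes the coefficient of $z^k$ by $\partial_gG(0,g_0)(\zeta^k-1)g_k$ on the left, and does not change it on the right. Since $\partial_gG(0,g_0)$ is a unit and $|\zeta^k-1|=|\varpi|$, we get $g_k\in\OO$. This proves the claim.

\smallskip
\emph{Step 4: the contradiction.} The series $\log(1+\varpi g)=\sum_{n\geqslant1}(-1)^{n-1}\varpi^ng^n/n$ converges $\ell$-adically. We have $|\varpi^n/n|\leqslant|\varpi|^2$ unless $n=1$ or $n=\ell$. Therefore
\[
\log(1+\varpi g)\equiv\varpi(g-g^\ell)\pmod{\varpi^2},
\]
where $g^\ell$ is the ordinary power. The identity $\Gamma^\ell=\mathrm{id}$ means that $\prod_{j<\ell}(1+\varpi\,g\circ\Gamma^j)=1$, so $\Tr\log(1+\varpi g)=0$. By Lemma \ref{lem:trace}(1),
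\[
\Tr(g^\ell)\equiv\Tr g\pmod{\ell\varpi}.
\]
By the same lemma, \eqref{eq:scaled} and the second equation in \eqref{eq:two}, the series $\Tr g$ is constant modulo $\ell\varpi$. Here we use that $s_1$ is a unit. On the other hand, $g\circ\Gamma^j\equiv g\pmod\varpi$ implies $(g\circ\Gamma^j)^\ell\equiv g^\ell\pmod{\ell\varpi}$, so that
\[
\Tr(g^\ell)\equiv\ell g^\ell\pmod{\ell\varpi}.
\]
Thus $g^\ell$ is constant modulo $\varpi$, and $g$ is constant modulo $\mm$.

By \eqref{eq:GV}, $\widetilde G$ is constant modulo $\mm$ as well. Hence $(\widetilde G\circ\Gamma-\widetilde G)/\varpi\equiv0\pmod\mm$. But $\widetilde V\circ\Gamma\equiv MBz^M\not\equiv0\pmod\mm$. This contradicts \eqref{eq:pend}.
\end{proof}

\section{Proof of Theorem \ref{thm:linear}}\label{sec:linear}

After rescaling $x$ we may assume that $\beta=4$. Since $w/H(w)=w+O(w^3)$, we can write
\[
H(w)\dot H(w)=f\big(w/H(w)\big),\qquad f(y)=\sum_{n\geqslant3}f_ny^n .
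\]
Let $\omega=\omega_q$ and $\kappa=(\omega+\omega^{-1})/2$. The derivative of a critical value is computed with the chain fixed. By Lemma \ref{lem:conic}, the derivative of $W_\omega$ is
\[
\frac1{q(\omega-\omega^{-1})}\sum_{j=0}^{q-1}\dot H(x_jt_j)(t_j-t_j^{-1})
=\frac1q\sum_{j=0}^{q-1}f\Big(\frac{\kappa Z_j}{1+Z_j^2}\Big),\qquad Z_j=\omega^{2j}Z .
\]
It vanishes if and only if $f(\kappa Z/(1+Z^2))$ contains no power $Z^k$ with $q\mid k$. The coefficient of $Z^k$ is $\kappa^kR_k(\kappa^{-2})$, where
\[
R_k(s)=\sum_{j\geqslant0,\ k-2j\geqslant3}(-1)^j\binom{k-j-1}{j}f_{k-2j}\,s^j .
\]
So the hypothesis is the linear system
\begin{equation}\label{eq:R}
R_k(s_q)=0\quad\text{for }q\geqslant q_0,\ q\mid k,\qquad\text{where }\ s_q=\frac4{2+\omega_q^2+\omega_q^{-2}} .
\end{equation}
The number $s_q$ generates the real subfield of the $q$-th cyclotomic field. Since $\zeta+\zeta^{-1}$ determines the order of a root of unity $\zeta$, the numbers $s_q$ and $s_{q'}$ are not conjugate over $\Q$ when $q\neq q'$.

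The system splits according to the parity of the index. The equations with $k=q$ determine all $f_n$ from those with $n<q_0$. The other equations are then linear conditions on these finitely many unknowns, with coefficients in cyclotomic fields. If there is a nonzero solution, there is therefore one which is supported on a single parity and has $f_n\in\Q(e^{2\pi i/m})$ for some $m$ and all $n<q_0$. Put $\nu=1$ if this parity is odd, and $\nu=2$ if it is even.

Take a prime $\ell>\max(m,3q_0)$ with $\ell\equiv1\pmod3$. Let $K$ be the field generated by the roots of unity of order prime to $\ell$. The indices $n<\nu\ell$ of our parity are prime to $\ell$, so $f_n\in K$ for all $n<\nu\ell$.

The number $k=\nu\ell+2$ is prime to $\ell$ and has two distinct divisors $q,q'\geqslant q_0$. Namely, take $q=k$, and $q'=k/3$ if $\nu=1$ or $q'=k/2$ if $\nu=2$. In the equation $R_k(s_q)-R_k(s_{q'})=0$ the unknown $f_k$ cancels, and what remains shows that $(k-2)(s_q-s_{q'})f_{\nu\ell}\in K$. Hence $f_{\nu\ell}\in K$, and $R_{\nu\ell}\in K[s]$.

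By \eqref{eq:R}, the polynomial $R_{\nu\ell}$ vanishes at $s_\ell$, and also at $s_{2\ell}$ if $\nu=2$. Since $K\cap\Q(e^{2\pi i/\ell})=\Q$, each of these numbers has degree $(\ell-1)/2$ over $K$. So $R_{\nu\ell}$ has at least $\nu(\ell-1)/2$ distinct roots. Its degree is at most $\nu(\ell-1)/2-1$, because only indices $n\geqslant3$ occur. Thus $R_{\nu\ell}=0$, that is, $f_n=0$ for all $n\leqslant\nu\ell$. As $\ell>q_0$, we get $f=0$, a contradiction. This proves Theorem \ref{thm:linear}. \qed

\appendix
\section{Periodic orbits of the one-sided conic}

\begin{lemma}\label{lem:conic}
Let $H=(1+4x^2)^{1/2}$, let $\omega$ have period $q\geqslant3$, and let $\kappa=(\omega+\omega^{-1})/2\ne0$. Put
\[
\Lambda=(1-\omega^2Z^2)(1-\omega^{-2}Z^2),\qquad x(Z)=\frac{\kappa\omega^{-1}Z}{1-\omega^{-2}Z^2},\qquad t(Z)=\frac{\omega-\omega^{-1}Z^2}{\sqrt\Lambda}.
\]
The chain defining $W_\omega(x(Z);H)$ is $x_j=x(\omega^{2j}Z)$, $t_j=t(\omega^{2j}Z)$. With $w=x(Z)t(Z)$ we have
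\begin{equation}\label{eq:conic}
\frac{w}{H(w)}=\frac{\kappa Z}{1+Z^2},\qquad t-t^{-1}=(\omega-\omega^{-1})H(w).
\end{equation}
Moreover, every one-sided conic is $\omega$-integrable.
\end{lemma}

\begin{proof}
We have $w=\kappa Z/\sqrt\Lambda$ and $\Lambda=(1+Z^2)^2-4\kappa^2Z^2$. Hence $H(w)=(1+Z^2)/\sqrt\Lambda$. Also $t^{-1}=(\omega^{-1}-\omega Z^2)/\sqrt\Lambda$. This gives \eqref{eq:conic}, as well as
\[
t+t^{-1}=2\kappa(1-Z^2)/\sqrt\Lambda,\qquad x(Z)\,t(Z)^2=x(\omega^2Z).
\]
Using $wH'(w)=4w^2/H(w)$, we find
\[
J(x,t)=\frac{\kappa\big(1-Z^4-(\omega^2-\omega^{-2})Z^2\big)}\Lambda=\kappa\,\frac{1+\omega^{-2}Z^2}{1-\omega^{-2}Z^2},
\qquad
J(xt^2,t^{-1})=\kappa\,\frac{1+\omega^2Z^2}{1-\omega^2Z^2}.
\]
The second expression is the first one evaluated at $\omega^2Z$. So \eqref{eq:euler} holds for all $j$. The product $t_0\cdots t_{q-1}$ has square $1$ and constant term $\omega^q$, so it equals $\omega^q$. By uniqueness, this is the chain defining $W_\omega$.

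The chain is stationary also at $j=0$, so its action is constant by \eqref{eq:mom}. Since $x(Z)$ is an invertible series, $H$ is $\omega$-integrable. The other one-sided conics are obtained by rescaling $x$.
\end{proof}

\end{document}
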